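\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mJ}{\mathcal{J}}
\DeclareMathOperator{\PG}{PG}

\title{\bfseries\Large Ryser's bound is attained in every uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ryser conjectured that the vertex cover number of an $r$-partite hypergraph is at most $r-1$ times its matching number. Hypergraphs reaching this bound were previously known only for a set of uniformities $r$ of density zero, the first missing value being $r=16$. We construct an intersecting $r$-partite hypergraph with cover number $r-1$ for every $r\ge2$. We also show that there are at least $2^{(4/9-o(1))r^2}$ non-isomorphic minimal such hypergraphs. The previous bound was $\exp(r^{1/2-o(1)})$, for a sparse sequence of $r$.
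\end{abstract}

\section{Introduction}

A hypergraph $H$ is \emph{$r$-partite} if its vertices are divided into $r$ \emph{sides} and each edge consists of one vertex from each side. A \emph{cover} is a set of vertices that meets all edges. We write $\tau(H)$ for the least size of a cover and $\nu(H)$ for the largest number of pairwise disjoint edges, and we call $H$ \emph{intersecting} if $\nu(H)=1$. Ryser's conjecture~\cite{Hen} is the inequality
\begin{equation}\label{eq:ryser}
\tau(H)\le (r-1)\,\nu(H)
\end{equation}
for $r$-partite $H$. It holds for $r=2$ by K\H onig's theorem, for $r=3$ by a theorem of Aharoni~\cite{Aha}, and for intersecting hypergraphs with $r\le5$ by work of Gy\'arf\'as and Tuza, see~\cite{Tuz}. We call $H$ \emph{extremal} if it satisfies~\eqref{eq:ryser} with equality.

Lov\'asz proposed to prove~\eqref{eq:ryser} by finding $r-1$ vertices whose deletion lowers the matching number. Clow, Haxell, and Mohar~\cite{CHM} showed that such vertices need not exist, and Abiad, Garbe, Povill, and Spiegel~\cite{AGPS} gave infinitely many examples of this, none of them extremal. Two recent preprints of OpenAI~\cite{OAI1,OAI2} disprove~\eqref{eq:ryser} itself for certain large $r$ for which $r-1$ is a prime power.

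For most $r$, however, it has remained unknown whether the ratio $\tau/\nu$ can even reach $r-1$. Truncated projective planes are extremal and exist when $r-1$ is a prime power. Examples for $r=7$, $11$, and $13$ were found individually~\cite{AP,ABW,FHMW}. Abu-Khazneh, Bar\'at, Pokrovskiy, and Szab\'o~\cite{ABPS} then settled all $r$ for which $r-2$ is a prime power, and Haxell and Scott~\cite{HS} settled $r=2q-1$ when $q$ and $q-1$ are both prime powers. These values form a set of density zero, which omits
\[
r=16,\ 22,\ 23,\ 35,\ 36,\ 37,\ 40,\ 41,\ \dots
\]
For general $r$, Haxell and Scott~\cite{HS} constructed intersecting hypergraphs with $\tau\ge r-3$ for large even $r$ and with $\tau\ge r-4$ for large odd $r$. This work leaves three questions.
\begin{enumerate}\itemsep0pt
\item Is there an extremal hypergraph for every $r$?
\item How many essentially different extremal hypergraphs are there?~\cite{ABPS}
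\item Can one come close to Ryser's bound without projective planes?~\cite{HS}
\end{enumerate}

Our main result answers the first question.

\begin{theorem}\label{thm:main}
For every $r\ge2$ there is an intersecting $r$-partite hypergraph $H$ with $\tau(H)=r-1$.
\end{theorem}

Disjoint copies of $H$ are extremal with any prescribed matching number. Thus there is no $r$ for which the factor $r-1$ in~\eqref{eq:ryser} can be lowered.

The proof is a recursion that places a smaller extremal hypergraph on each line through the origin of an affine plane. This framework is due to Haxell and Scott~\cite{HS}. Their general construction attaches the whole of the smaller hypergraph to each point of the line, and its bound on $r-\tau$ grows by one at each step. Their construction for $r=2q-1$ avoids the loss by attaching different edges to different points, but it needs two planes of consecutive orders. We use this second idea and add two ingredients. First, an edge with a vertex of degree one may be repeated, so that a small hypergraph can fill a long line; the construction produces new vertices of degree one and can therefore be iterated. Second, Blokhuis' theorem on blocking sets~\cite{Blo} controls the covers of the resulting hypergraph. When the smaller hypergraph has three edges, we recover the construction of~\cite{ABPS} for planes of prime order.

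For the second question, call an intersecting extremal hypergraph \emph{minimal} if deleting any edge lowers its cover number. There is just one for $r=3$, see~\cite{HNS}, while~\cite{ABPS} gives $\exp(r^{1/2-o(1)})$ of them when $r-2$ is a prime power. The freedom in our recursion yields many more, with no arithmetic condition on $r$.

\begin{theorem}\label{thm:count}
As $r\to\infty$, there are at least $2^{(4/9-o(1))r^2}$ pairwise non-isomorphic minimal intersecting $r$-partite hypergraphs with cover number $r-1$.
\end{theorem}

Towards the third question, we give a doubling operation that uses no finite geometry and reaches $\tau\ge r-2\lceil\log_2 r\rceil$.

\medskip
\noindent\textbf{Outline.} Section~\ref{sec:prelim} states the two results we quote and provides the base cases. Section~\ref{sec:main} describes the recursion and proves Theorem~\ref{thm:main}. Section~\ref{sec:additional} contains the proof of Theorem~\ref{thm:count} and the doubling operation. Section~\ref{sec:conclusion} returns to Lov\'asz' conjecture and lists what remains open.

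\section{Preliminaries}\label{sec:prelim}

Hypergraphs are finite and have no isolated vertices. The vertex set and edge set of $H$ are written $V_H$ and $E_H$. A \emph{leaf} is a vertex contained in exactly one edge. Our induction keeps track of the following property.

\begin{definition}
A side of an $r$-partite hypergraph is \emph{good} if it has exactly $r-1$ vertices and one of them is a leaf.
\end{definition}

Each side is a cover, so a hypergraph with a good side has $\tau\le r-1$.

Throughout, $p$ is a prime. We regard the projective plane $\PG(2,p)$ as the affine plane $\FF_p^2$ together with a line at infinity. Blokhuis proved that a set of points of $\PG(2,p)$ which meets every line and contains no line has size at least $3(p+1)/2$. We use the dual statement.

\begin{theorem}[Blokhuis~\cite{Blo}]\label{thm:blokhuis}
Let $p$ be an odd prime. If fewer than $3(p+1)/2$ lines cover all points of $\PG(2,p)$, then they include all $p+1$ lines through some point.
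\end{theorem}

\begin{theorem}[Nagura~\cite{Nag}]\label{thm:nagura}
For every integer $n\ge25$ there is a prime $p$ with $n<p<6n/5$.
\end{theorem}

The base cases are subhypergraphs of truncated projective planes.

\begin{lemma}\label{lem:base}
For every prime $p$ there is an intersecting $(p+1)$-partite hypergraph with cover number $p$, two good sides, and at most $p^2$ edges.
\end{lemma}

\begin{proof}
Let $Q=(\FF_p\setminus\{0\})^2$ and $S=Q\cup\{(1,0),(0,1)\}$. The vertices of the hypergraph are the affine lines meeting $S$, divided into sides by direction. Each point of $S$ gives an edge, consisting of the $p+1$ lines through it. Any two points are collinear, so the hypergraph is intersecting. All $p$ horizontal lines meet $S$, and the horizontal axis meets it only in $(1,0)$. Hence the horizontal side is good, and so is the vertical side.

Suppose that at most $p-1$ lines cover $S$. Every line meets one of the axes and so contains at most $p-1$ points of $Q$. Since $|Q|=(p-1)^2$, each line of the cover contains exactly $p-1$ points of $Q$, and no two of them meet in $Q$. A non-vertical line through $(1,0)$ has a second point on the axes, so the cover must use the vertical line through $(1,0)$. Likewise it uses the horizontal line through $(0,1)$. These two lines meet in $(1,1)\in Q$, a contradiction.
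\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix an odd prime $p$ and an integer $k$ with
\begin{equation}\label{eq:range}
2\le k\le (p+1)/2 .
\end{equation}
In particular $k\le p-1$. Let $G$ be an intersecting $(k+1)$-partite hypergraph with $\tau(G)=k$ and sides $U_0,U_1,\dots,U_k$, of which $U_0$ and $U_1$ are good. Fix a leaf $u_*\in U_0$ and let $f_*$ be the edge containing it. From $G$ we build an extremal hypergraph with $p+k$ sides.

Let $P=\FF_p^2\setminus\{0\}$ and let $\mD$ be the set of the $p+1$ affine lines through the origin. We call the other affine lines \emph{outer}. Each $x\in P$ lies on $p$ outer lines and on one line $L_x\in\mD$. A \emph{labelling} is a map $\lambda\colon P\to U_0$ such that, on each $L\in\mD$, each of the $k-1$ vertices of $U_0\setminus\{u_*\}$ is the label of exactly one point. The remaining $p-k\ge1$ points of $L\setminus\{0\}$ then have label $u_*$, so every label occurs on every $L\in\mD$.

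\begin{definition}\label{def:lift}
Given a labelling $\lambda$, the vertices of $H(G,\lambda)$ are the outer lines and the pairs $(L,v)$ with $L\in\mD$ and $v\in V_G\setminus U_0$. For each $x\in P$ and each $f\in E_G$ with $\lambda(x)\in f$, it has the edge
\[
e(x,f)=\{\text{outer lines through }x\}\ \cup\ \{(L_x,v)\mid v\in f\setminus U_0\}.
\]
We say that this edge is \emph{located at} $x$.
\end{definition}

The outer lines in $e(x,f)$ determine $x$, and the remaining vertices together with $\lambda(x)$ determine $f$. Hence different pairs $(x,f)$ give different edges.

\begin{lemma}\label{lem:structure}
The hypergraph $H(G,\lambda)$ is $(p+k)$-partite and intersecting, and it has at least two good sides.
\end{lemma}

\begin{proof}
As sides take the $p+1$ sets
\[
W_L=\{\text{outer lines parallel to }L\}\cup(\{L\}\times U_1),\qquad L\in\mD,
\]
and the $k-1$ sets $\mD\times U_j$ with $2\le j\le k$. For $L\ne L_x$, the only vertex of $e(x,f)$ in $W_L$ is the line through $x$ parallel to $L$. The $k$ vertices of $f\setminus U_0$ supply exactly one vertex in $W_{L_x}$ and one in each $\mD\times U_j$. So the hypergraph is $(p+k)$-partite.

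Consider two edges $e(x,f)$ and $e(y,g)$. If $x=y$ or $L_x\ne L_y$, then some outer line contains both $x$ and $y$, and it belongs to both edges. Otherwise $x$ and $y$ are distinct points of one line $L\in\mD$, and it suffices to show that $f$ and $g$ meet outside $U_0$. If $\lambda(x)\ne\lambda(y)$, then $f$ and $g$ differ in $U_0$, so this holds because $G$ is intersecting. If $\lambda(x)=\lambda(y)$, then the common label is $u_*$ and $f=g=f_*$.

Finally, we show that every $W_L$ is good. It has $(p-1)+k$ vertices. Let $w\in U_1$ be a leaf of $G$ and let $f$ be its edge. If $f$ contained $u_*$, then the nonempty set $f\setminus\{u_*,w\}$ would be a cover of $G$ of size $k-1$. Hence the vertex of $f$ in $U_0$ is not $u_*$, and so it labels exactly one point of $L$. It follows that $(L,w)$ is a leaf.
\end{proof}

The main step is to determine the cover number.

\begin{theorem}\label{thm:lift}
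For every labelling $\lambda$ we have $\tau(H(G,\lambda))=p+k-1$.
\end{theorem}

\begin{proof}
A good side gives the upper bound. Suppose that $C$ is a cover with $|C|\le p+k-2$. Let $A$ be the set of outer lines in $C$. For $L\in\mD$, put $C_L=\{v\mid (L,v)\in C\}$ and let $Z_L$ be the set of points of $L$ that lie on a line of $A$. Then
\[
|C|=|A|+\sum_{L\in\mD}|C_L| .
\]

We first claim that
\begin{equation}\label{eq:local}
|Z_L|+|C_L|\ge k\qquad\text{for every }L\in\mD.
\end{equation}
Given $f\in E_G$, choose $x\in L\setminus\{0\}$ with $\lambda(x)\in f$. Since $C$ meets $e(x,f)$, either $x\in Z_L$ or $f$ meets $C_L$. Thus $\lambda(Z_L)\cup C_L$ is a cover of $G$, which proves~\eqref{eq:local}.

Let $\mJ=\{L\in\mD\mid C_L\ne\emptyset\}$. At least one edge is located at each point of $P$, so the lines of $A\cup\mJ$ cover $P$. Form $\mB$ from $A\cup\mJ$ by adding the line at infinity and, if $\mJ$ is empty, one line through the origin. Viewed as projective lines, the members of $\mB$ cover $\PG(2,p)$. By~\eqref{eq:range},
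\[
|\mB|\le|C|+2\le p+k<\tfrac32(p+1).
\]
Theorem~\ref{thm:blokhuis} gives a point $z$ such that $\mB$ contains every line through $z$. We distinguish three cases, using in each that an outer line meets a line of $\mD$ in at most one point.

\begin{enumerate}
\item[(i)] \emph{The point $z$ is at infinity.} Let $L\in\mD$ have direction $z$. Then $A$ contains the $p-1$ outer lines parallel to $L$, which contribute nothing to $Z_L$. Hence $|A|\ge p-1+|Z_L|$, and~\eqref{eq:local} gives
\[
|C|\ge|A|+|C_L|\ge p-1+k .
\]
\item[(ii)] \emph{The point $z$ lies in $P$.} Let $L=L_z$. Then $A$ contains the $p$ outer lines through $z$, which together contribute only the point $z$ to $Z_L$. Again $|A|\ge p-1+|Z_L|$, and so $|C|\ge p-1+k$.
\item[(iii)] \emph{The point $z$ is the origin.} Then $\mB$ contains more than one line through the origin, so $\mJ$ is nonempty and therefore $\mJ=\mD$. Fix $L\in\mD$. Each of the other $p$ lines of $\mD$ accounts for a vertex of $C$, and $|A|\ge|Z_L|$. By~\eqref{eq:local},
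\[
|C|\ge p+|Z_L|+|C_L|\ge p+k .
\]
\end{enumerate}
Each case contradicts $|C|\le p+k-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $r=2$ take a single edge. We prove by induction that for every $r\ge3$ there is an intersecting $r$-partite hypergraph $H_r$ with $\tau(H_r)=r-1$ and two good sides. Lemma~\ref{lem:base} provides $H_r$ for $r\in\{3,4,6,12\}$.

For every other $r\ge3$ there is an odd prime $p$ with
\begin{equation}\label{eq:prime}
p+2\le r\le(3p+1)/2 .
\end{equation}
For $r\le44$ this is read from the following table.
\begin{center}
\begin{tabular}{@{}lcccccccc@{}}
\toprule
$p$ & 3 & 5 & 7 & 11 & 13 & 19 & 23 & 29\\
\midrule
$r$ & 5 & 7--8 & 9--11 & 13--17 & 15--20 & 21--29 & 25--35 & 31--44\\
\bottomrule
\end{tabular}
\end{center}
For $r\ge45$, Theorem~\ref{thm:nagura} with $n=\lceil 2r/3\rceil$ gives a prime $p$ with $2r/3<p<(4r+4)/5\le r-2$, which satisfies~\eqref{eq:prime}.

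Put $k=r-p$. Then~\eqref{eq:range} holds and $3\le k+1<r$, so we may take $G=H_{k+1}$. By Lemma~\ref{lem:structure} and Theorem~\ref{thm:lift}, the hypergraph $H_r=H(G,\lambda)$ has the required properties for any labelling $\lambda$.
\end{proof}

For example, take $p=13$ and let $G$ be the $4$-partite hypergraph with six edges from Lemma~\ref{lem:base}. The result is an intersecting $16$-partite hypergraph with $210$ edges and cover number $15$.

\section{Additional constructions}\label{sec:additional}

We first vary the labelling. Any subhypergraph of $H(G,\lambda)$ with the same cover number turns out to determine which points have label $u_*$, and this leads to Theorem~\ref{thm:count}.

\begin{lemma}\label{lem:recover}
In the setting of Section~\ref{sec:main}, let $M$ be a subhypergraph of $H(G,\lambda)$ with $\tau(M)=p+k-1$. For $x\in P$, we have $\lambda(x)\ne u_*$ if and only if at least two edges of $M$ are located at $x$.
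\end{lemma}

\begin{proof}
If $\lambda(x)=u_*$, then $e(x,f_*)$ is the only edge of $H(G,\lambda)$ located at $x$.

Suppose that $\lambda(x)\ne u_*$ and that at most one edge of $M$ is located at $x$. Choose $f\in E_G$ containing $\lambda(x)$ such that this edge, if it exists, is $e(x,f)$. The edges $f$ and $f_*$ differ in $U_0$, so they share a vertex $v\notin U_0$. Put $L=L_x$. The vertex $(L,v)$ covers all edges of $M$ located at $x$ or at a point of $L$ with label $u_*$. For each of the other $k-2$ points of $L\setminus\{0\}$, take one outer line through it. Together with the $p-1$ outer lines parallel to $L$, we obtain $p+k-2$ vertices that meet every edge of $M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $p$ be the least prime greater than $2r/3$ and put $k=r-p$. By the prime number theorem, $p=(2/3+o(1))r$ and $k=(1/2+o(1))p$, and~\eqref{eq:range} holds for large $r$. Let $G=H_{k+1}$ be the hypergraph from the proof of Theorem~\ref{thm:main}.

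We need a crude bound on the size of $H(G,\lambda)$. Condition~\eqref{eq:range} implies $k+1\le\frac35(p+k)$, so the recursion has $O(\log r)$ steps. It starts with at most $r^2$ edges, and each step multiplies the number of edges by at most $r^2$. Hence $H(G,\lambda)$ has at most $N=r^{O(\log r)}$ vertices.

The number of sets $X\subseteq P$ with exactly $k-1$ points on each line of $\mD$ is
\[
\binom{p-1}{k-1}^{p+1}=2^{(1-o(1))p^2}=2^{(4/9-o(1))r^2}.
\]
For each such $X$, choose a labelling $\lambda_X$ that takes the value $u_*$ exactly on $P\setminus X$. Delete edges from $H(G,\lambda_X)$ as long as the cover number stays $r-1$, and discard isolated vertices. This gives a minimal intersecting extremal hypergraph $M_X$.

Fix a hypergraph $M$ and suppose that $\varphi\colon M\to M_X$ is an isomorphism. For each of the $2(p-1)$ horizontal and vertical outer lines, record its preimage under $\varphi$, or record that it is not a vertex of $M_X$. This record determines the location $(a,b)$ of $\varphi(e)$ for every $e\in E_M$. Indeed, if $a\ne0$, then the only vertical outer line in $\varphi(e)$ is the one through $(a,0)$, and if $a=0$, then there is none. The horizontal lines determine $b$ in the same way. By Lemma~\ref{lem:recover}, the record therefore determines $X$.

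There are at most $(N+1)^{2p}=2^{O(r\log^2r)}$ records. So each isomorphism class contains $M_X$ for at most $2^{o(r^2)}$ sets $X$, and the theorem follows.
\end{proof}

We now turn to the construction without planes. It uses the rows and transversals of a grid, which form the standard example for the Gy\'arf\'as--Lehel conjecture on cross-intersecting hypergraphs, see~\cite{CFGLT}.

\begin{proposition}\label{prop:double}
Let $m\ge1$. From an intersecting $s$-partite hypergraph $G$ with $\tau(G)\ge m$ one can construct an intersecting $(s+m+1)$-partite hypergraph with cover number at least $2m$.
\end{proposition}

\begin{proof}
Place disjoint copies $G_1$ and $G_2$ of $G$ in the first $s$ sides. Add a grid with $m$ rows and $m+1$ columns, with each column in a new side. A \emph{transversal} consists of one cell from each row, all in different columns. There are two kinds of edges. An edge of the first kind is the union of any edge of $G_1$ and any row. An edge of the second kind is the union of any edge of $G_2$ and any transversal, completed by a new leaf in the side that the transversal misses. Edges of the same kind meet in $G_1$ or $G_2$, and edges of different kinds meet in the grid.

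Take a minimum cover $C$. We may assume that it contains none of the added leaves, since each can be replaced by another vertex of its edge. Then $C$ covers $G_1$ or meets every row, and $C$ covers $G_2$ or meets every transversal. By Hall's theorem, a set meeting every transversal contains an $a\times(m+2-a)$ subgrid for some $1\le a\le m$, and so has more than $m$ cells. Thus each of the four alternatives needs at least $m$ vertices. This gives $|C|\ge2m$ unless both requirements are met in the grid. In that case $C$ also meets the $m-a$ rows outside the subgrid, so
\[
|C|\ge a(m+2-a)+(m-a)=m+a(m+1-a)\ge2m. \qedhere
\]
\end{proof}

Start from the $1$-partite hypergraph with one edge. To reach cover number at least $t\ge2$, apply Proposition~\ref{prop:double} with $m=\lceil t/2\rceil$. By induction this uses at most $t+2\lceil\log_2t\rceil$ sides. Further sides consisting of leaves do not change the cover number. Hence doubling alone gives an intersecting $r$-partite hypergraph with $\tau\ge r-2\lceil\log_2r\rceil$ for every $r$.

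\section{Concluding remarks}\label{sec:conclusion}

An edge of an intersecting hypergraph is a cover. Theorem~\ref{thm:main} therefore shows that, for every $r\ge2$, the largest cover number of an intersecting $r$-partite hypergraph is either $r-1$ or $r$. Our method does not decide between the two, since the hypergraphs $H(G,\lambda)$ always have a side of size $r-1$. The least $r$ for which Ryser's conjecture fails remains unknown. We also do not know whether the logarithmic loss of the doubling operation can be avoided without finite geometry.

Abiad, Garbe, Povill, and Spiegel~\cite{AGPS} suggested that extremal hypergraphs might satisfy Lov\'asz' conjecture in every uniformity, as they do for $r=3$~\cite{HNS}. This fails for every $r\ge4$ that admits an intersecting $r$-partite hypergraph $F$ with $\tau(F)=r$, and so for the values of $r$ in~\cite{OAI1,OAI2}. To see this, choose two vertices $x,y$ of an edge $f$ of $F$, and let $H$ consist of two copies of $F$ that share only $x$ and $y$. A cover of $H$ has at least $r$ vertices in each copy, and the two copies of $f$ form a cover, so $\tau(H)=2r-2$. Now let $S$ be a set of $r-1$ vertices. One copy of $F$ contains at most $\lfloor(r-1)/2\rfloor+2\le r-1$ vertices of $S\cup\{x,y\}$ and so has an edge avoiding them. The other copy has an edge avoiding $S$, and these two edges are disjoint. Thus $\nu(H-S)=\nu(H)=2$, and $H$ is an extremal counterexample to Lov\'asz' conjecture. It would be interesting to know whether one exists for $r=4$.

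\begin{thebibliography}{99}\small

\bibitem{AGPS} A.~Abiad, F.~Garbe, X.~Povill, and C.~Spiegel. Infinitely many counterexamples to a conjecture of Lov\'asz. arXiv:2506.21286, 2025.

\bibitem{ABPS} A.~Abu-Khazneh, J.~Bar\'at, A.~Pokrovskiy, and T.~Szab\'o. A family of extremal hypergraphs for Ryser's conjecture. \emph{J. Combin. Theory Ser. A} 161 (2019), 164--177.

\bibitem{AP} A.~Abu-Khazneh and A.~Pokrovskiy. Intersecting extremal constructions in Ryser's conjecture for $r$-partite hypergraphs. \emph{J. Combin. Math. Combin. Comput.} 103 (2017), 81--104.

\bibitem{Aha} R.~Aharoni. Ryser's conjecture for tripartite 3-graphs. \emph{Combinatorica} 21 (2001), 1--4.

\bibitem{ABW} R.~Aharoni, J.~Bar\'at, and I.~M.~Wanless. Multipartite hypergraphs achieving equality in Ryser's conjecture. \emph{Graphs Combin.} 32 (2016), 1--15.

\bibitem{Blo} A.~Blokhuis. On the size of a blocking set in $\PG(2,p)$. \emph{Combinatorica} 14 (1994), 111--114.

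\bibitem{CFGLT} G.~Chen, S.~Fujita, A.~Gy\'arf\'as, J.~Lehel, and \'A.~T\'oth. Around a biclique cover conjecture. arXiv:1212.6861, 2012.

\bibitem{CHM} A.~Clow, P.~Haxell, and B.~Mohar. A counterexample to a conjecture of Lov\'asz. arXiv:2505.05339, 2025.

\bibitem{FHMW} N.~Franceti\'c, S.~Herke, B.~D.~McKay, and I.~M.~Wanless. On Ryser's conjecture for linear intersecting multipartite hypergraphs. \emph{European J. Combin.} 61 (2017), 91--105.

\bibitem{HNS} P.~Haxell, L.~Narins, and T.~Szab\'o. Extremal hypergraphs for Ryser's conjecture. \emph{J. Combin. Theory Ser. A} 158 (2018), 492--547.

\bibitem{HS} P.~E.~Haxell and A.~D.~Scott. A note on intersecting hypergraphs with large cover number. \emph{Electron. J. Combin.} 24(3) (2017), P3.26.

\bibitem{Hen} J.~R.~Henderson. \emph{Permutation decompositions of $(0,1)$-matrices and decomposition transversals}. PhD thesis, California Institute of Technology, 1971.

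\bibitem{Nag} J.~Nagura. On the interval containing at least one prime number. \emph{Proc. Japan Acad.} 28 (1952), 177--181.

\bibitem{OAI1} OpenAI. A counterexample to Ryser's covering conjecture. Preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAI2} OpenAI. Balanced counterexamples to Ryser's conjecture at prime orders. Preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Tuz} Zs.~Tuza. Ryser's conjecture on transversals of $r$-partite hypergraphs. \emph{Ars Combin.} 16B (1983), 201--209.

\end{thebibliography}

\end{document}
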